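\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\norm}{Norm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Cartan modular curves]{Cartan modular curves and the generalized Fermat equation $x^{2m}-y^{2m}=z^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m\ge2$ and let $p$ be a prime that is large in terms of $m$. We show that $x^{2m}-y^{2m}=z^p$ has no non-trivial primitive solution unless $m$ is a power of a prime $r\ge7$ and $r\mid z$. We also exclude this last case for an explicit set of primes $r$ of positive density. The proof uses a Frey curve over $\Q(\zeta_r)^+$ with totally negative discriminant, and shows without computing any newforms that level lowering must lead to a curve with complex multiplication. That curve is eliminated by a criterion of Kamienny type for non-split Cartan modular curves, valid in every degree.
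\end{abstract}
\maketitle

\section{Introduction}

For integers $k,l,n\ge2$, the \textbf{generalized Fermat equation} of signature $(k,l,n)$ is
\[
x^k+y^l=z^n .
\]
We call an integer solution \textbf{primitive} when $\gcd(x,y,z)=1$, and \textbf{non-trivial} when $xyz\neq0$. Darmon and Granville \cite{DG} proved that each signature with $1/k+1/l+1/n<1$ admits only finitely many primitive solutions. The \textbf{Fermat--Catalan conjecture} predicts that finiteness persists when the signature varies. It is known for a short list of one-parameter families, surveyed in \cite{BCDY}.

This paper concerns the signatures $(2m,p,2m)$, that is, the equation
\begin{equation}\label{eqn:main}
x^{2m}-y^{2m}=z^p .
\end{equation}
For even $m$ it was solved by Darmon \cite{Da} and Darmon--Merel \cite{DM}. For $3\mid m$ it is covered by Kraus \cite{Kr} and by \cite{BCDY}. As far as we know, no value of $m$ coprime to $6$ had been settled, even for large $p$. Consider the following condition on a prime $r$:
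\begin{equation}\label{eqn:star}
r\equiv1\ (\mathrm{mod}\ 4),\text{ and some odd prime $q$ has $(q-1)\mid(r-1)$ and $\left(\tfrac rq\right)=-1$.}\tag{$*$}
\end{equation}
It holds for all $r\equiv5\pmod{12}$ and all $r\equiv13,17\pmod{20}$.

\begin{thm}\label{thm:1}
For every $m\ge2$ there is a constant $C_m$ with the following property. If $p>C_m$ is prime and \eqref{eqn:main} has a non-trivial primitive solution, then $m$ is a power of a prime $r\ge7$ which does not satisfy \eqref{eqn:star}, and $r\mid z$.
\end{thm}

Applying \cite{DG} to the primes $p\le C_m$ (and Fermat's theorem when $m=p=2$), we obtain the Fermat--Catalan conjecture for infinitely many new families.

\begin{cor}
Suppose $m\ge2$ is not a prime power, or is a power of a prime satisfying \eqref{eqn:star}. Then only finitely many pairs of coprime integers $(x,y)$ make $x^{2m}-y^{2m}$ a perfect power.
\end{cor}

Theorem~\ref{thm:1} leaves open the case $m=r^k$, $r\mid z$ for the remaining primes $r$; we return to it at the end of the paper.

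Equation \eqref{eqn:main} is a special case of $x^r+y^r=z^p$, to which Freitas \cite{recipes} attached Frey curves over $K=\Q(\zeta_r)^+$. Two difficulties arise there. First, the relevant Hilbert newforms can be computed only for small $r$. Second, the trivial solution $(1,0,1)$ gives a newform that cannot be eliminated by comparing traces. The unconditional results so far therefore assume that $2$ or $r$ divides $x+y$ \cite{Mo,FN,BCDF}, or insert a suitable coefficient in front of $z^p$ \cite{Fr}. Newforms with complex multiplication are discarded in \cite{CPV}, but subject to a conjecture from Darmon's program.

We deal with the first difficulty by choosing a Frey curve whose $2$-division field is $\Q(\zeta_r)$. Following Freitas and Siksek \cite{FS}, we pass from a sequence of solutions to one fixed elliptic curve over $K$. All conjugates of its Legendre parameter lie on the unit circle. An argument in the style of Kronecker, fed with local information at $2$ and $3$, then forces $j=1728$ (Section~\ref{sec:Kron}). Traces at $3$ are also exploited, in other ways, in \cite{Fr,FK}.

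The second difficulty is thereby reduced to a problem about Cartan subgroups. Over $\Q$ this problem was solved by Darmon and Merel \cite{DM}. We need it over fields of arbitrary degree, and prove the following.

\begin{thm}\label{thm:2}
For every $d\ge1$ there is a constant $c(d)$ with the following property. Let $E$ be an elliptic curve over a number field $K$ of degree $d$, let $P\in E(K)$ have order $2$, and let $p,q>c(d)$ be distinct primes. Suppose there is an integer $k\ge1$ such that, for every $\sigma:K\to\overline\Q_q$,
\[
(E^\sigma,P^\sigma)\cong(\overline\Q_q^\times/\kappa_\sigma^\Z,\,-1)\ \text{ over }\overline\Q_q,\qquad v_q(\kappa_\sigma)=kp .
\]
Then the image of $\overline\rho_{E,p}$ does not lie in the normalizer of a Cartan subgroup of $\GL_2(\F_p)$.
\end{thm}

The strategy is that of Kamienny \cite{Ka} and Merel \cite{Me}, and the split case follows from a result of Parent \cite{Pa}. The new ingredient is a linear independence theorem for winding cycles on the non-split Cartan curve (Lemma~\ref{lem:indep}). We prove it by intersecting these cycles with closed geodesics and evaluating the resulting Sali\'e sums.

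\section{Proof of Theorem~\ref{thm:2}}\label{sec:Cartan}

We enlarge $c(d)$ whenever necessary. Fix an isomorphism $\C\cong\overline\Q_q$. Write $v=v_q$, and let $\OO$ and $\F$ be the valuation ring and residue field of $\overline\Q_q$.

For each modular curve $X$ below, $S$ denotes the space of holomorphic differentials. Let $S^0\subseteq S$ be the sum of the Hecke eigenspaces that belong to newforms $g$ with $L(g,1)\ne0$. The Jacobian of $X$ is isogenous over $\Q$ to a product of modular abelian varieties $A_g$; for the Cartan curve see \cite{Ch,DM}. By Kolyvagin--Logachev \cite{KL}, $S^0$ is the space of differentials on a quotient with finitely many rational points. Together with the Manin--Drinfeld theorem this gives the following identity of $q$-adic integrals. If $\sum P_i$ is a $\Q$-rational divisor and the $c_i$ are cusps, then
\begin{equation}\label{eqn:chab}
\sum_i\int_{c_i}^{P_i}F=0\qquad\text{for all }F\in S^0 .
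\end{equation}

\begin{lem}\label{lem:newton}
Let $t_1,\dots,t_e$ have the same valuation $k\ge1$, where $1\le e\le2d$. Then $v(\sum t_i^n)=nk$ for some $1\le n\le e$. Moreover $v(t^j/j)>nk$ whenever $v(t)\ge k$ and $j>n$.
\end{lem}
\begin{proof}
If there were no such $n$, Newton's identities would give $v(\prod t_i)>ek$. The second claim holds because $q>2d+1$.
\end{proof}

\subsection*{The split case}
Let $X=X_0(p)$. Let $\mathbb T$ be its Hecke algebra and $I$ the annihilator of the winding element. Parent \cite[Proposition 1.9]{Pa} shows that, for $p$ large in terms of $N$, the symbols $T_n\{0,\infty\}$ with $n\le 2N$ are linearly independent over every field. Applying a putative relation to the integral cycle $(T_2-3)\{0,\infty\}$, we see that $T_1,\dots,T_N$ are independent in $(\mathbb T/I)\otimes\F$. By duality, $S^0$ contains forms with coefficients in $\OO$ whose first $N$ coefficients are prescribed. We take $N=2d$. Note that $w_p=-1$ on $S^0$.

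Suppose the image of $\overline\rho_{E,p}$ normalizes a split Cartan subgroup. Then $E$ gives a point of $X$ over a field of degree at most $2d$. Each conjugate of this point is of one of two kinds. Either it lies in the residue disc of $\infty$ with parameter $\kappa_\sigma$, or its image under $w_p$ lies in that disc with a parameter $t$ satisfying $t^p=\kappa_\sigma$. For $F=\sum a_j\kappa^j\,d\kappa/\kappa$, these contribute $\sum a_j\kappa_\sigma^j/j$ and $-\sum a_jt^j/j$ to \eqref{eqn:chab}.

Apply Lemma~\ref{lem:newton} to the parameters $t$, or to the $\kappa_\sigma$ if there are no conjugates of the second kind. Choose $F$ integral with $a_n=1$ and $a_j=0$ for $j<n$. Since $p>n$, the $n$-th power sum dominates all other terms of \eqref{eqn:chab}. This is a contradiction.

\subsection*{The non-split Cartan curve}
Fix a non-square $D\in\F_p$, and put $\psi(x)=e^{2\pi ix/p}$. Let $\cQ$ be the set of binary quadratic forms $Q=[A,B,C]$ over $\F_p$ of discriminant $D$. Such a form has $AC\ne0$. The group $\GL_2(\F_p)$ acts by $Q\cdot M=(Q\circ M)/\det M$, and preserves the pairing
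\[
\langle Q,Q'\rangle=BB'-2AC'-2A'C .
\]
The stabilizer of $\pm Q$ is the normalizer of a non-split Cartan subgroup.

Let $\Gamma=\Gamma_0(2)$. Let $\widetilde X$ be the quotient of $\mathbb H^*\times\cQ$ by $(\gamma\tau,Q)\sim(\tau,Q\cdot\gamma)$ for $\gamma\in\Gamma$, and let $X$ be its quotient by $Q\mapsto-Q$. Then $X$ is the modular curve over $\Q$ attached to $X_0(2)\times_{X(1)}X_{\mathrm{ns}}^+(p)$.

An element of $S$ is a family of cusp forms $f_Q=f_{-Q}$ with $f_{Q\cdot\gamma}=f_Q|\gamma$. Taking $\gamma=\mat1101$ gives
\[
f_{[A,B,C]}=\sum_{n\ge1}a_n(f,A)\,\psi(nB/2A)\,t^n,\qquad t=e^{2\pi i\tau/p}.
\]
The cusps above $\infty\in X_0(2)$ are thus indexed by $A\in\F_p^\times/\pm1$, and have parameter $t$.

For $p\nmid n$, let $\cM_n$ be the set of matrices $\mat ab0{n/a}$ with $a$ an odd positive divisor of $n$ and $0\le b<n/a$. The Hecke correspondence is
\[
T_n(\tau,Q)=\sum_{M\in\cM_n}(M\tau,Q\cdot M^{-1}).
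\]
We have $T_{2n}=T_2T_n$, and the usual computation gives $a_1(T_nf,A)=a_n(f,nA)$. For $c\in\F_p^\times$ define the \textbf{winding cycles}
\[
z_{n,c}=\sum_{M\in\cM_n}\sum_{Q\in\cQ}\psi\bigl(cB(Q\cdot M)\bigr)\,(M\{0,\infty\},Q)=T_nz_{1,c},
\]
where $B(Q)$ is the middle coefficient of $Q$.

\begin{lem}\label{lem:cycles}
The $z_{n,c}$ define classes in $H_1(X,\OO)$ that are fixed by the complex conjugation of $X$. They satisfy $z_{n,-c}=z_{n,c}=z_{2n,c}$. There are a constant $\omega\ne0$ and a linear map $\mathcal L:S\to S^0$ such that
\[
a_n(\mathcal Lf,A)=\omega^{-1}\int_{z_{n,n/2A}}f\qquad(p\nmid n).
\]
\end{lem}
\begin{proof}
The cusp $(\infty,Q)$ depends only on $A$, and $(0,Q)$ depends only on $C$. In both cases $B$ is free and $\sum_B\psi(cB)=0$, so $z_{1,c}$ is closed. Complex conjugation sends $(\tau,[A,B,C])$ to $(-\overline\tau,[-A,B,-C])$, and so fixes $z_{1,c}$. The map $Q\mapsto-Q$ gives $z_{n,-c}=z_{n,c}$.

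Next,
\[
z_{2,c}-z_{1,c}=\sum_Q\psi(c(A+B))\,(\{\tfrac12,\infty\},Q).
\]
The matrix $\mat1{-1}2{-1}\in\Gamma$ reverses this path and changes the sign of $A+B$. On $X$ the sum therefore equals its own negative, and so vanishes. Applying $T_n$ gives $z_{2n,c}=z_{n,c}$.

Finally, for $c=1/2A$, orthogonality gives
\[
\sum_Q\psi(cB)f_Q=p\sum_{p\nmid n}a_n(f,nA)\,t^n .
\]
Taking Mellin transforms, $\int_{z_{1,c}}f=\omega\,a_1(\mathcal Lf,A)$, where $\mathcal L$ is the value at $s=1$ of $\sum_{p\nmid n}T_nn^{-s}$. On the eigenspace of $g$, this series is $(1-T_22^{-s})^{-1}$ times $L(g,s)$ with its Euler factors at $2$ and $p$ removed. The eigenvalues of $T_2$ have absolute value at most $\sqrt2$. Hence $\mathcal L$ is well defined, commutes with the $T_n$, and takes values in $S^0$. Now replace $f$ by $T_nf$.
\end{proof}

\begin{lem}\label{lem:indep}
Let $p\ne q$ be large in terms of $N$. Let $c_1,\dots,c_N\in\F_p^\times$ be distinct up to sign. Then the classes $z_{n,c_i}$, with $n\le N$ odd, are linearly independent in $H_1(X,\F)$.
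\end{lem}
\begin{proof}
Suppose there is a non-trivial relation. We may assume that it involves $c_1$, and we let $n$ be maximal such that $z_{n,c_1}$ has a non-zero coefficient.

\emph{Step 1: test cycles.} Let $R$ be an integral binary quadratic form of positive non-square discriminant $\Delta$. Let $\alpha$ be a fundamental segment on its geodesic for the stabilizer of $R$ in $\Gamma$. For $u\in\F_p$, the chain
\[
y_u=\sum_Q\psi(u\langle R,Q\rangle)\,(\alpha,Q)
\]
is a cycle on $\widetilde X$.

Let $R'$ be $\Gamma$-equivalent to $R$, let $M\in\cM_{n'}$, and write $R'\circ M=[A,b,C]$. The geodesic of $R'$ crosses $M\{0,\infty\}$ exactly when $AC<0$, and then with sign $\operatorname{sgn}A$. There are finitely many such \emph{crossings} $(R',M)$, because $b^2-4AC=n'^2\Delta$. Up to a universal sign, the intersection number on $\widetilde X$ is
\[
y_u\cdot z_{n',c}=\sum_{\text{crossings}}\operatorname{sgn}(A)\sum_{Q\in\cQ}\psi(\langle\xi,Q\rangle),\qquad
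\xi=\frac{u}{n'}[A,b,C]+[0,c,0].
\]
The discriminant of $\xi$ is
\[
\delta_{c,s}(u)=\Delta u^2+2csu+c^2,\qquad s=b/n' .
\]
Detect the condition $\langle Q,Q\rangle=D$ by additive characters and complete the square. This leaves a Sali\'e sum, whose evaluation \cite[Lemma 12.4]{IK} gives, for $\xi$ of discriminant $\delta\neq0$,
\begin{equation}\label{eqn:salie}
\sum_{Q\in\cQ}\psi(\langle\xi,Q\rangle)=-p\sum_{w^2=D\delta}\psi(w).
\end{equation}
This is zero if $\delta$ is a square in $\F_p$. Otherwise it is $-p$ times a cyclotomic unit, and so is non-zero in $\F$.

\emph{Step 2: choice of $R$.} One of $5,13,65$ is a square modulo $p$; call it $\Delta_0$. The primitive form $\Delta_0n^2X^2-4Y^2$ represents infinitely many primes. Write such a prime as
\[
P=\Delta_0n^2h^2-\beta^2,\qquad\beta\ne0\text{ even}.
\]
Then $P\equiv1\pmod4$ and $\gcd(\beta,n)=1$. Take $R=[1,0,-\Delta_0h^2]$, so that $\Delta=4\Delta_0h^2$ is a square modulo $p$.

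Since $R\circ\mat1\beta0n=[1,2\beta,-P]$, there is a crossing with $n'=n$ and $b=2\beta$. Any crossing with $n'=n$ and $b=\pm2\beta$ has $AC=-P$. Also $A$ is a value of $R$ at a vector (odd, even), so $A\equiv1\pmod4$. Hence all these crossings have $A>0$. Put $s_0=2\beta/n$, a fraction with exact denominator $n$.

Let $\mathcal B$ be the finite set of all numbers $\pm s$ arising from crossings with $n'\le N$ odd. For $s\in\mathcal B$, the roots $x_s$ of $\Delta x^2+2sx+1$ are imaginary quadratic of absolute value $\Delta^{-1/2}$. Moreover $x_{s_0}$ generates $\Q(\sqrt{-P})$. Let $Z_P$ be the set of all ratios $x_{s_0}/x_s$ other than $\pm1$.

Suppose a number field $H$ does not contain $\sqrt{-P}$. We claim that $Z_P\cap H=\emptyset$. Indeed, if $\varrho=x_{s_0}/x_s\in H$, then the non-trivial automorphism of $H(x_{s_0})/H$ conjugates both $x_{s_0}$ and $x_s$. So $\varrho$ is real, and as $|\varrho|=1$ we get $\varrho=\pm1$.

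We can therefore choose, for each $n$ and $\Delta_0$ and independently of $p$, a list of $N$ primes $P$ whose sets $Z_P$ are pairwise disjoint. For large $p$ these sets remain disjoint modulo a fixed prime above $p$. We select $P$ from the list so that $Z_P$ contains none of the $N-1$ ratios $c_i/c_1$ with $i\neq 1$.

\emph{Step 3: choice of $u$.} For large $p$, the polynomial $\delta_{c_1,s_0}\in\F_p[u]$ is separable. It is coprime to every other $\delta_{c_i,s}$ with $s\in\mathcal B$. For $i\ne1$ this follows from the choice of $P$, since the roots of $\delta_{c,s}$ are the $cx_s$. For $i=1$ it holds because the two polynomials differ by $2c_1(s-s_0)u$.

The number of these polynomials is bounded in terms of $N$. By Weil's bound, there is a $u\in\F_p$ at which one monic irreducible factor of $\delta_{c_1,s_0}$ is a non-square, while all the other monic irreducible factors of the $\delta_{c_i,s}$ are non-zero squares. As $\Delta$ is a square, $\delta_{c_1,s_0}(u)$ is the only non-square among the values $\delta_{c_i,s}(u)$.

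Pull the relation back to $\widetilde X$, which replaces each $z_{n',c}$ by $z_{n',c}+z_{n',-c}$, and intersect it with $y_u$. Note that $\delta_{-c,s}=\delta_{c,-s}$. By \eqref{eqn:salie}, only the crossings with $c=\pm c_1$ and $s=\pm s_0$ survive, the two signs being equal. These crossings have $n\mid n'$, so $n'=n$ by maximality. They all have positive sign, and their number is positive and bounded in terms of $N$. For large $q$ it follows that the coefficient of $z_{n,c_1}$ is zero, a contradiction.
\end{proof}

\begin{lem}\label{lem:integral}
Let $F\in S$, and suppose $a_n(F,A)\in\OO$ for all $A$ and all $n$ prime to $p$. Then all the coefficients $a_n(F,A)$ lie in $\OO$.
\end{lem}
\begin{proof}
Suppose not. View $F_Q$ as a differential on the curve $Y$ of level $\Gamma_0(2)\cap\Gamma(p)$, which has good reduction at $q$. After scaling, the expansion principle gives a non-zero regular differential on $Y_\F$ whose expansion involves only powers of $t^p$. It is fixed by $\mat1101$, and also by the non-split torus stabilizing $Q$. These generate $\SL_2(\F_p)$. Since $Y_\F\to X_0(2)_\F$ is tamely ramified, the differential descends to a regular differential on a curve of genus $0$. This is impossible.
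\end{proof}

\subsection*{The non-split case}
Suppose the image of $\overline\rho_{E,p}$ normalizes a non-split Cartan subgroup. Then $(E,P)$ gives a point of $X(K)$. Its conjugate under $\sigma$ lies in the residue disc of a cusp $A_\sigma$ above $\infty$, with a parameter $t_\sigma$ satisfying $t_\sigma^p=\kappa_\sigma$. Thus $v(t_\sigma)=k$.

Call the cusps $A_\sigma$ \emph{occupied}. There is an occupied cusp $A$ such that $A/2^i$ is unoccupied for $1\le i\le d$. Otherwise we would have $2^j\equiv\pm1\pmod p$ for some $1\le j\le d^2$. Let $n\le d$ be given by Lemma~\ref{lem:newton}, applied to those $t_\sigma$ with $A_\sigma=A$.

Consider the classes $z_{j,j/2A'}$ with $j\le n$ and $A'$ occupied. By Lemma~\ref{lem:cycles} we may replace the first index by its odd part. The pair $(j,A')$ then gives the same indices as $(n,A)$ only if $j=n/2^i$ and $A'=\pm A/2^i$, which forces $i=0$. By Lemma~\ref{lem:indep}, there is therefore an $\OO$-linear map $\varphi:H_1(X,\OO)\to\OO$ that is $1$ on $z_{n,n/2A}$ and $0$ on the other classes.

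Integration identifies $S$ with the dual of the part of $H_1(X,\C)$ fixed by complex conjugation. Choose $f\in S$ corresponding to $\omega\varphi$, and put $F=\mathcal Lf\in S^0$. By Lemmas~\ref{lem:cycles} and~\ref{lem:integral}, $F$ has integral expansions. We have $a_n(F,A)=1$, and $a_j(F,A')=0$ for the other pairs with $j\le n$ and $A'$ occupied. Now \eqref{eqn:chab} reads
\[
\sum_\sigma\sum_{j\ge1}a_j(F,A_\sigma)\,t_\sigma^j/j=0 .
\]
By Lemma~\ref{lem:newton}, the left-hand side has valuation $nk$. This contradiction proves Theorem~\ref{thm:2}.

\section{Proof of Theorem~\ref{thm:1} when $\gcd(m,6)>1$}\label{sec:small}

For even $m$, we use that $x^4-y^4=z^p$ has no non-trivial primitive solution for $p\ge11$ \cite{Da,DM}. For $3\mid m$, we use the theorem of Kraus \cite{Kr}: if $p\ge17$, then every non-trivial primitive solution of $X^3+Y^3=z^p$ has $v_2(XY)=1$. This cannot happen when $X$ and $-Y$ are squares.

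\section{Cyclotomic Preliminaries}

From now on $r\ge5$ is prime and $\zeta$ is a primitive $r$-th root of unity. Put
\[
L=\Q(\zeta),\qquad\theta=\zeta+\zeta^{-1},\qquad K=\Q(\theta),\qquad\pi=2-\theta .
\]
We need the following standard facts; see for example \cite[Section 3]{AS}. The element $\pi$ is totally positive, has norm $r$, and generates the prime $\fr$ of $K$ above $r$. We have $L=K(\sqrt{-\pi})$. Finally, $2+\theta=\eta^2$ for a unit $\eta$ of $K$.

\section{The Descent}\label{sec:descent}

Let $(x,y,z)$ be a non-trivial primitive solution of
\begin{equation}\label{eqn:r}
x^{2r}-y^{2r}=z^p,\qquad p>r .
\end{equation}
The factors $x-\xi y$ with $\xi^{2r}=1$ are pairwise coprime away from $2r$. So their valuations at primes not dividing $2r$ are multiples of $p$. We group these factors in two ways, each time obtaining an element
\[
\beta=e^2a^2+\pi b^2
\]
with $e$ a unit of $K$ and $a,b$ coprime non-zero integers.

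\medskip
\noindent\textbf{Type I.} Put
\[
e=1,\qquad a=x^2-y^2,\qquad b=xy,\qquad\beta=x^4-\theta x^2y^2+y^4 .
\]
Then $z^p=a\norm(\beta)$. If $z$ is odd, then $a$ is odd and $b$ is even.

\medskip
\noindent\textbf{Type II.} Suppose $z$ is even. Change the sign of $y$ if necessary so that $x\equiv y\pmod4$, and put
\[
e=\eta,\qquad a=\frac{x+y}2,\qquad b=\frac{x-y}2,\qquad\beta=x^2+\theta xy+y^2 .
\]
Then $a$ is odd. Since $2^p$ divides $x^2-y^2=4ab$, we have $4\mid b$.

\medskip
For both types, $a$ and $\beta$ are coprime away from $\fr$, and $p$ divides $v_\fq(a)$ and $v_\fq(\beta)$ for all $\fq\nmid2r$.

\section{The Frey Curve}

To either type we attach a curve of the shape used in \cite{BS} for signature $(p,p,2)$:
\[
E\;:\;Y^2=X^3+2\pi bX^2+\pi\beta X .
\]
The quadratic factor on the right has discriminant $-4\pi e^2a^2$, so $K(E[2])=L$. The invariants are
\[
c_4=16\pi(\pi b^2-3e^2a^2),\qquad\Delta=-64\pi^3e^2a^2\beta^2,\qquad j=\frac{64(3e^2a^2-\pi b^2)^3}{e^2a^2\beta^2}.
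\]
The next lemma is read off from these formulae.

\begin{lem}\label{lem:Frey}
\begin{enumerate}
\item[(i)] At $\fq\nmid2r$ the curve $E$ is semistable and $p\mid v_\fq(\Delta)$. The reduction is multiplicative exactly when $\fq\mid a\beta$.
\item[(ii)] If $\fq\nmid2r$ divides $a$, then $v_\fq(j)=-2v_\fq(a)$, and $(0,0)$ reduces to a non-singular point.
\item[(iii)] If $r\nmid a$, then $E$ has potentially good reduction at $\fr$ and $v_\fr(\Delta)=3$. Inertia at $\fr$ then acts on $E[p]$ through a group of order $4$.
\item[(iv)] If $a$ is odd and $b$ is even, then the Legendre parameter
\[
\frac{\pi b-ea\sqrt{-\pi}}{\pi b+ea\sqrt{-\pi}}\in L
\]
is congruent to $-1$ modulo $2b$ at every prime above $2$.
\end{enumerate}
\end{lem}

We shall often count points modulo $4$. Suppose $Y^2=X^3+AX^2+BX$ has good reduction at an odd prime $\fq$. Its number of points over $\F_\fq$ is divisible by $4$ exactly when the curve or its quotient by $(0,0)$ has full $2$-torsion over $\F_\fq$. Hence
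\begin{equation}\label{eqn:mod4}
\text{the number of points is }2\bmod4\iff B\text{ and }A^2-4B\text{ are both non-squares in }K_\fq .
\end{equation}

\section{A closer look at the primes above $2$}

\begin{lem}\label{lem:two}
Let $k/\Q_2$ be finite and unramified. Let $E/k$ be an elliptic curve with full $2$-torsion, and let $n$ be an odd prime.
\begin{enumerate}
\item[(i)] Inertia acts on $E[n]$ through the quaternion group $Q_8$ if and only if some Legendre parameter of $E$ has the form $\lambda=1+2u$ with $u$ a unit.
\item[(ii)] Suppose this holds and $[k:\Q_2]$ is odd. Let $w\in k$ be the cube root of $\lambda u$. Then the class of $1+2w$ in $k^\times/k^{\times2}$ is determined by the Galois module $E[n]$.
\end{enumerate}
\end{lem}
\begin{proof}
When the reduction is potentially good, the kernel $I_0$ of the action of inertia $I$ on $E[n]$ is independent of $n$ \cite{ST}. We can always choose $\lambda$ to be a unit. Put $\nu=v(1-\lambda)$.

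Suppose the inertia image is $Q_8$. It is non-abelian, so the reduction is potentially supersingular and $v(j)>0$. Hence $\nu\le3$. A cube root of the discriminant lies in $k(E[3])$, so $3\mid4+2\nu$. Thus $\nu=1$.

Conversely, let $\lambda=1+2u$ with $u$ a unit, and let $w_1,w_2,w_3$ be the cube roots of $\lambda u$. The Legendre model has $c_4=16(1+2w_i^3)$ and discriminant $(4w_i^2)^3$. Let $M$ be the field generated by the $x$-coordinates of the points of order $3$. The resolvent cubic of the $3$-division polynomial shows that $M$ is generated by the square roots of the three numbers
\[
c_4-12\cdot4w_i^2=16(w_i-1)^2(1+2w_i).
\]
As $\prod(1+2w_i)=(2\lambda-1)^2$, we obtain $M=k(\sqrt{1+2w_1},\sqrt{1+2w_2},\sqrt{1+2w_3})$, even if some $w_i$ equals $1$. In an unramified field, a square that is $1$ modulo $2$ is $1$ modulo $4$. So no $1+2w_i$ is a square in the maximal unramified extension of $k$. The projective image of inertia on $E[3]$ is therefore a four-group, and its image in $\SL_2(\F_3)$ is $Q_8$.

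For (ii), note that $Q_8$ acts absolutely irreducibly. An element of the Galois group is therefore scalar on $E[3]$ if and only if it centralizes $I/I_0$. So $E[n]$ determines $M$. When $[k:\Q_2]$ is odd, $M/k$ is dihedral of order $8$. It is the splitting field of $(X^2-1-2w_2)(X^2-1-2w_3)$, where $w_1=w$. Its cyclic subgroup of order $4$ fixes the square root of
\[
(1+2w_2)(1+2w_3)(2w_2-2w_3)^2\in-3(1+2w)\,k^{\times2}.\qedhere
\]
\end{proof}

\section{Modularity and Level Lowering}

Let $\cP$ be an infinite set of primes, and suppose that for each $p\in\cP$ we are given a non-trivial primitive solution of \eqref{eqn:r}. Let $E_p$ be the associated Frey curves, all of the same type. We freely replace $\cP$ by infinite subsets.

\begin{lem}\label{lem:ll}
There is a Hilbert newform $\ff$ over $K$ of parallel weight $2$, with rational eigenvalues and level supported on $2r$, such that $\overline\rho_{E_p,p}\cong\overline\rho_{\ff,p}$ for $p\in\cP$. For each $\fq\nmid2r$, all but finitely many of the $E_p$ have good reduction at $\fq$ and satisfy $a_\fq(E_p)=a_\fq(\ff)$.
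\end{lem}
\begin{proof}
All elliptic curves over $K$ are modular. This is \cite{FLS} for $r=5$ and \cite{DNS} for $r=7$. For $r\ge11$ it is Yoshikawa's theorem \cite{Yo} for real abelian fields unramified at $3$, $5$ and $7$. The curve $E_p$ is semistable above $p$, so $\overline\rho_{E_p,p}$ is irreducible for large $p$ by \cite[Theorem 2]{FSirred}.

By Lemma~\ref{lem:Frey}(i) and level lowering \cite[Theorem 7]{FS}, this representation arises from a newform whose level is supported on $2r$ and has bounded exponents. There are finitely many such newforms, so we may assume that the same one $\ff$ occurs for all $p\in\cP$.

Fix $\fq\nmid2r$. Modulo a prime above $p$, the eigenvalue $a_\fq(\ff)$ is congruent to $a_\fq(E_p)$ if the reduction is good, and to $\pm(\norm\fq+1)$ otherwise. These integers are bounded, so for large $p$ the congruence is an equality. The Ramanujan bound \cite{Bl} excludes the second possibility. In particular the eigenvalues of $\ff$ are rational.
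\end{proof}

Applying this to Type I, where $z^p=a\norm(\beta)$, gives the following.

\begin{cor}\label{cor:small}
Let $q\nmid2r$ be a prime. If $p$ is large in terms of $q$ and $r$, then $q\nmid z$ for every non-trivial primitive solution of \eqref{eqn:r}. In particular $3\nmid x^2-y^2$, and so $3\mid xy$.
\end{cor}

From now on we make two assumptions.
\begin{itemize}
\item Either $r$ satisfies \eqref{eqn:star}, or $r\nmid z$ for all $p\in\cP$.
\item The integers $z$ all have the same parity. We use Type I if they are odd, and Type II if they are even.
\end{itemize}
Thus $a$ is odd and $b$ is even. By Lemmas~\ref{lem:Frey}(iv) and~\ref{lem:two}, inertia at each prime above $2$ acts on $E_p[p]$ through $Q_8$.

\begin{lem}\label{lem:F}
There is an elliptic curve
\[
F\;:\;Y^2=X^3+AX^2+BX,\qquad A^2-4B\in-\pi K^{\times2},
\]
over $K$ with the same $L$-function as $\ff$, such that $F[p]\cong E_p[p]$ for $p\in\cP$.
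\end{lem}
\begin{proof}
Since $Q_8$ acts absolutely irreducibly, $\ff$ is supercuspidal above $2$. A rational newform of parallel weight $2$ with a discrete series component corresponds to an elliptic curve \cite[Theorem 8]{FS}; call it $F$.

By Lemma~\ref{lem:ll}, $\#F(\F_\fq)$ is even for all $\fq\nmid2r$, and is divisible by $4$ when $\fq$ splits in $L$. By Chebotarev, $F$ has a $K$-point of order $2$, and so has a model $Y^2=X^3+AX^2+BX$. By \eqref{eqn:mod4}, the absolute Galois group of $L$ is the union of the kernels of the quadratic characters attached to $B$ and to $A^2-4B$. No group is the union of two proper subgroups, so one of these two numbers is a square in $L$. After a $2$-isogeny we may assume that it is $A^2-4B$. It remains to show that $A^2-4B$ is not a square in $K$.

Suppose first that $r\nmid z$. By Lemma~\ref{lem:Frey}(iii), inertia at $\fr$ acts on $F[p]$ through a group of order $4$. So $F$ has potentially good reduction at $\fr$, and its discriminant $16B^2(A^2-4B)$ has odd valuation there.

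Suppose instead that \eqref{eqn:star} holds, with the prime $q$. We have $\norm(\beta)=(U^r+V^r)/(U+V)$, where $(U,V)$ is $(x^2,-y^2)$ or $(x,y)$. For large $p$ we have $q\nmid U+V$, by Corollary~\ref{cor:small}. Since $(q-1)\mid(r-1)$, it follows that $\norm(\beta)\equiv1\pmod q$. As $[K:\Q]$ is even, both $\norm(\pi\beta)$ and $\norm(-\pi)$ are congruent to $r$, a non-square modulo $q$.

Hence $\pi\beta$ is a non-square at some $\fq\mid q$. Likewise $-\pi$ is a non-square at some prime above $q$, and so at all of them, because $L/\Q$ is abelian. By \eqref{eqn:mod4} and Lemma~\ref{lem:ll}, $\#F(\F_\fq)\equiv2\pmod4$. So $F$ does not have full $2$-torsion over $K$.
\end{proof}

\section{The curve $F$ has complex multiplication}\label{sec:Kron}

Let $\lambda\in L$ be the ratio of the two roots of $X^2+AX+B$. It is a Legendre parameter of $F$. The two roots are complex conjugate, so $\lambda\overline\lambda=1$. Hence
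\[
T=\frac{A^2}B=\lambda+2+\lambda^{-1}=\frac{(\lambda+1)^2}{\lambda}\in K
\]
has all its conjugates in $[0,4)$.

The number $\lambda$ is a unit at primes not dividing $2r$, since $F$ has good reduction there. It is a unit at every prime fixed by complex conjugation, in particular at the prime above $r$. At a prime above $2$, Lemma~\ref{lem:two}(i) shows that $v(\lambda)\in\{0,1,-1\}$. In these three cases respectively, the Legendre parameter
\[
\lambda_1=\lambda,\qquad\lambda_1=1-\lambda,\qquad\lambda_1=1-\lambda^{-1}
\]
has the form $1+2u$ with $u$ a unit. In particular $2T$ is an algebraic integer.

\begin{lem}\label{lem:CM}
We have $T=0$, and so $j(F)=1728$.
\end{lem}
\begin{proof}
\textbf{Type I.} By Corollary~\ref{cor:small}, $3\mid b$ for large $p$. So $j(E_p)\equiv0$ at every prime above $3$, and $E_p$ is supersingular there. The curve $F$ has the same traces, so it too is supersingular at these primes. Thus $\lambda\equiv-1\pmod3$. It follows that $2T/9$ is an algebraic integer with all conjugates in $[0,8/9)$, and so $T=0$.

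\medskip
\noindent\textbf{Type II.} Let $f$ be the order of $2$ modulo $r$. If $f$ is even, complex conjugation fixes the primes above $2$. Then $\lambda$ is a unit, and hence a root of unity by Kronecker's theorem. As $\lambda\equiv1\pmod2$ and $\lambda\ne1$, we get $\lambda=-1$.

Suppose $f$ is odd. Let $k$ be the completion of $L$ at a prime above $2$; it is unramified of degree $f$ over $\Q_2$. Since $4\mid b$, the curve $E_p$ has a Legendre parameter congruent to $-1$ modulo $8$. Its invariant in Lemma~\ref{lem:two}(ii) is therefore the class of $3$. The same then holds for $F$:
\begin{equation}\label{eqn:three}
1+2w\in3k^{\times2},\qquad w^3=\lambda_1u .
\end{equation}
This forces $w\equiv u\equiv1\pmod2$. Hence $\lambda/2^{v(\lambda)}\equiv1\pmod2$ in all three cases.

Let $\phi\in\mathrm{Gal}(L/\Q)$ be the Frobenius at $2$. It fixes each prime above $2$, so $\phi(\lambda)/\lambda$ is a unit, and hence a root of unity. It is congruent to $1$ modulo $2$, so it is $\pm1$. As $\phi$ has odd order, $\phi(\lambda)=\lambda$.

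Thus $\lambda$, $u$ and $w$ lie in $\Q_2$. Because $f$ is odd, \eqref{eqn:three} holds already in $\Q_2$. So $w\equiv1\pmod4$, which gives $u\equiv3\pmod4$ and $\lambda_1\equiv-1\pmod8$. Put $W=2T$. If $v(\lambda)=0$, then $W\in128\Z_2$. If $v(\lambda)=\pm1$, then $\lambda^{\pm1}=-2u$, and
\[
W=-4u+4-u^{-1}\in1+4\Z_2 .
\]

Now consider
\[
G=2^{-84}\,W^{12}H^7,\qquad H=(W-1)(W-5)^2(W-9)^2 .
\]
For $W\in1+4\Z_2$ we have $2^7\mid(W-1)(W-5)(W-9)$ and $2^5\mid(W-5)(W-9)$, so $2^{12}\mid H$. For $W\in128\Z_2$ we have $2^{84}\mid W^{12}$. Hence $G$ is an algebraic integer.

We claim that $W^{12/7}|H|<2^{12}=4096$ for real $W\in[0,8]$.
\begin{itemize}
\item On $[0,1]$ it is at most $25\cdot81=2025$.
\item On $[1,5]$ it is at most $\bigl(W(9-W)\bigr)^2(W-1)(5-W)^2\le(81/4)^2\cdot256/27=3888$.
\item On $[5,8]$ it is at most $8^{12/7}\cdot7\cdot4^2<4032$.
\end{itemize}
So all conjugates of $G$ have absolute value less than $1$, and $G=0$. Hence $T\in\{0,\frac12,\frac52\}$.

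If $T\neq0$, then $1-4/T=(A^2-4B)/A^2$ is a square in $L$. For $T=\frac52$ this gives $\sqrt{-15}\in L$, which is false. For $T=\frac12$ it gives $\sqrt{-7}\in L$, so $r=7$. Then $3$ is inert in $L$, and $\fq=3\OO_K$ has residue field $\F_{27}$. Both $-1$ and $-\pi$ are non-squares modulo $\fq$. Since $3\mid xy$, we have $\beta\equiv1\pmod3$, so $\pi\beta$ is a square modulo $\fq$. By \eqref{eqn:mod4}, $4\mid\#E_p(\F_\fq)$. On the other hand, $B=2A^2$ and $A^2-4B$ are both non-squares in $K_\fq$, so $\#F(\F_\fq)\equiv2\pmod4$. This contradicts Lemma~\ref{lem:ll}.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}

We first show that the set $\cP$ of the last two sections cannot exist.

\medskip
\noindent\textbf{Case I: $z$ is odd.} By Lemmas~\ref{lem:F} and~\ref{lem:CM}, the image of $\overline\rho_{E_p,p}$ lies in the normalizer of a Cartan subgroup. In particular its order is prime to $p$.

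We claim that $r\nmid a$. Otherwise $v_\fr(\beta)=1$ and $v_r(a)\equiv-1\pmod p$, so that
\[
v_\fr(j(E_p))=1-(r-1)v_r(a)\equiv r\pmod p .
\]
This valuation is negative and prime to $p$, so the image would contain an element of order $p$.

Suppose $|x+y|=1$ or $|x-y|=1$. Then $z^p=x^{2r}-(x\pm1)^{2r}$ with $|z|>1$. The polynomial on the right has $2r-1$ simple zeros, so $p$ is bounded by the theorem of Schinzel and Tijdeman \cite{SchT}.

For large $p$, the integer $a=(x+y)(x-y)$ is therefore a product of two coprime factors of absolute value greater than $1$. So it has a prime divisor $q\ne p$, and $q\nmid2r$. Let $d=(r-1)/2$. By Corollary~\ref{cor:small} we have $q>c(d)$ once $p$ is large. By Lemma~\ref{lem:Frey}(ii), at every prime above $q$ the curve $E_p$ is a form of a Tate curve whose parameter has valuation $2v_q(a)$, a positive multiple of $p$. The point $(0,0)$ lies on the identity component, and so corresponds to $-1$. This contradicts Theorem~\ref{thm:2}.

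\medskip
\noindent\textbf{Case II: $z$ is even.} By Lemma~\ref{lem:CM}, $F$ is supersingular at the primes above $3$. Hence so is $E_p$ for large $p$. Then $j(E_p)\equiv0$ at these primes, which gives $3\mid b$. But $b=(x-y)/2$, so $3\mid z$. This contradicts Corollary~\ref{cor:small}.

\medskip
We have shown that, for $p$ large in terms of $r$, a non-trivial primitive solution of \eqref{eqn:r} has $r\mid z$, and exists only if \eqref{eqn:star} fails. Note that $r=5$ satisfies \eqref{eqn:star}, with $q=3$.

Now let $(x,y,z)$ be a non-trivial primitive solution of \eqref{eqn:main} with $p$ large in terms of $m$. By Section~\ref{sec:small}, $m$ is coprime to $6$. For each prime $r\mid m$, the triple $(x^{m/r},y^{m/r},z)$ solves \eqref{eqn:r}. So $r\mid z$, and $r$ does not satisfy \eqref{eqn:star}. If $m$ had a second prime divisor $r'$, then $r'\mid z$, contradicting Corollary~\ref{cor:small} for $r$. Thus $m$ is a power of $r$, and Theorem~\ref{thm:1} is proved.

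\medskip
\noindent\textbf{Remark.} The assumption that $r\nmid z$ or that \eqref{eqn:star} holds was needed only in Lemma~\ref{lem:F}, to rule out a curve $F$ with full $2$-torsion over $K$. We have not been able to remove it in general. For some further primes the gap can be closed by other means. Billerey, Chen, Dieulefait and Freitas \cite[Corollary 1.5]{BCDF} show that $x^r+y^r=z^p$ has no non-trivial primitive solution with $r\mid z$ and $p$ large, for a list of primes $r$ that includes $11$, $19$, $59$, $67$, $83$, $107$, $131$ and $139$. Together with Theorem~\ref{thm:1}, this settles \eqref{eqn:main} for large $p$ when $m$ is a power of one of these primes. For $m\le22$, the only case we leave open is $m=7$ with $7\mid z$.

\begin{thebibliography}{99}
\bibitem{AS} S. Anni and S. Siksek, \emph{Modular elliptic curves over real abelian fields and the generalized Fermat equation $x^{2\ell}+y^{2m}=z^p$}, Algebra Number Theory 10 (2016).
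\bibitem{BCDY} M. A. Bennett, I. Chen, S. R. Dahmen and S. Yazdani, \emph{Generalized Fermat equations: a miscellany}, Int. J. Number Theory 11 (2015).
\bibitem{BS} M. A. Bennett and C. M. Skinner, \emph{Ternary Diophantine equations via Galois representations and modular forms}, Canad. J. Math. 56 (2004).
\bibitem{BCDF} N. Billerey, I. Chen, L. Dieulefait and N. Freitas, \emph{Legendre descent for generalized Fermat equations}, arXiv:2612.35775.
\bibitem{Bl} D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative Geometry and Number Theory, Vieweg, 2006.
\bibitem{CPV} P.-J. Cazorla Garc\'ia, A. Pacetti and L. Villagra-Torcomian, \emph{Trivial solutions in generalized Fermat equations}, arXiv:2611.10667.
\bibitem{Ch} I. Chen, \emph{The Jacobians of non-split Cartan modular curves}, Proc. London Math. Soc. 77 (1998).
\bibitem{Da} H. Darmon, \emph{The equation $x^4-y^4=z^p$}, C. R. Math. Rep. Acad. Sci. Canada 15 (1993).
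\bibitem{DG} H. Darmon and A. Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. 27 (1995).
\bibitem{DM} H. Darmon and L. Merel, \emph{Winding quotients and some variants of Fermat's Last Theorem}, J. Reine Angew. Math. 490 (1997).
\bibitem{DNS} M. Derickx, F. Najman and S. Siksek, \emph{Elliptic curves over totally real cubic fields are modular}, Algebra Number Theory 14 (2020).
\bibitem{recipes} N. Freitas, \emph{Recipes to Fermat-type equations of the form $x^r+y^r=Cz^p$}, Math. Z. 279 (2015).
\bibitem{Fr} N. Freitas, \emph{On Fermat-type equations of signature $(r,r,p)$}, arXiv:2609.32509.
\bibitem{FK} N. Freitas and A. Kraus, \emph{Asymptotic Fermat over almost all real quadratic fields}, arXiv:2612.28053.
\bibitem{FLS} N. Freitas, B. V. Le Hung and S. Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. 201 (2015).
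\bibitem{FN} N. Freitas and F. Najman, \emph{Two results on $x^r+y^r=dz^p$}, arXiv:2207.05585.
\bibitem{FS} N. Freitas and S. Siksek, \emph{The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields}, Compos. Math. 151 (2015).
\bibitem{FSirred} N. Freitas and S. Siksek, \emph{Criteria for irreducibility of mod $p$ representations of Frey curves}, J. Th\'eor. Nombres Bordeaux 27 (2015).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, American Mathematical Society, 2004.
\bibitem{Ka} S. Kamienny, \emph{Torsion points on elliptic curves over fields of higher degree}, Int. Math. Res. Not. (1992).
\bibitem{KL} V. A. Kolyvagin and D. Yu. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).
\bibitem{Kr} A. Kraus, \emph{Sur l'\'equation $a^3+b^3=c^p$}, Experiment. Math. 7 (1998).
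\bibitem{Me} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996).
\bibitem{Mo} D. Mocanu, \emph{Asymptotic Fermat for signatures $(r,r,p)$ using the modular approach}, arXiv:2212.10627.
\bibitem{Pa} P. Parent, \emph{Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres}, J. Reine Angew. Math. 506 (1999).
\bibitem{SchT} A. Schinzel and R. Tijdeman, \emph{On the equation $y^m=P(x)$}, Acta Arith. 31 (1976).
\bibitem{ST} J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. 88 (1968).
\bibitem{Yo} S. Yoshikawa, \emph{Modularity of elliptic curves over abelian totally real fields unramified at 3, 5, and 7}, J. Th\'eor. Nombres Bordeaux 30 (2018).
\end{thebibliography}

\end{document}
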